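\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\w}{\wedge}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Non-collapsed almost nonnegatively curved manifolds without nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study closed manifolds that carry metrics of almost nonnegative sectional curvature with diameter one and volume bounded away from zero. We show that in every dimension $n\geq 16$ there is such a manifold which has no metric of nonnegative sectional curvature, and not even one of nonnegative Ricci curvature. Our examples are homeomorphic to $S^{10}\times T^{n-10}$.
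\end{abstract}

\section{Introduction}

A closed manifold is called {\em almost nonnegatively curved}\footnote{Unless it is qualified, ``curvature'' means sectional curvature.} if for every $\eps>0$ it has a metric with $\sec\geq-\eps$ and $\diam\leq1$. How far this condition is from nonnegative curvature is a basic question in comparison geometry. The two classes of manifolds are different, as nilmanifolds and certain sphere bundles over tori show (\cite{FY}, \cite{BK}). These examples are obtained by shrinking the fibers of a bundle, so their volumes tend to zero. For the general theory, see \cite{FY} and \cite{KPT}.

Much more can be said if the volumes stay bounded below. A subsequence then converges to a nonnegatively curved Alexandrov space, which is homeomorphic to the manifold by Perelman's stability theorem (\cite{Ka}). So the manifold carries a {\em singular} metric of nonnegative curvature, and one asks whether it also carries a smooth one. In dimension three, M.~Simon proved that it does (\cite{Si}). In all dimensions, R.~Bamler, E.~Cabezas-Rivas and B.~Wilking proved the corresponding gap theorem for several conditions preserved by the Ricci flow. For instance, given $n,D,v$ there is an $\eps>0$ such that a closed $n$-manifold with $\diam\leq D$, $\vol\geq v$ and curvature operator at least $-\eps$ admits a metric with nonnegative curvature operator; the same holds for the complex sectional curvature (\cite[Corollary~3]{BCW}). Their method does not apply to the sectional curvature, for which the question has, to our knowledge, remained open in all dimensions $n\geq4$.

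Recently, F.~Galaz-Garc\'ia, C.~Qian, L.~Tadman and W.~Tuschmann showed that non-diffeomorphic manifolds can converge to the same Alexandrov space without collapse and with a lower curvature bound (\cite{GQTT}). The manifolds in their examples are all nonnegatively curved, so they leave the question undecided. We answer it in the negative.

\begin{thm}\label{thm:main}
For every $n\geq16$ there are a closed smooth $n$-manifold $M$, homeomorphic to $S^{10}\times T^{n-10}$, and a number $v>0$ with the following properties.
\begin{enumerate}
\item For every $\eps>0$, $M$ has a metric with $\sec\geq-\eps$, $\diam\leq1$ and $\vol\geq v$.
\item $M$ has no metric of nonnegative Ricci curvature.
\end{enumerate}
\end{thm}

Thus the non-collapsed gap theorem fails for the sectional curvature, and for every curvature condition between it and the Ricci curvature.

The examples are easy to describe. Let $\Sigma$ be a homotopy $(m+1)$-sphere with an embedded disk $D^{m+1}$, and let $\Sigma^\circ$ be the complement of the interior of this disk, so that $\partial\Sigma^\circ=S^m$. Let $T=\R^k/\Z^k$, and let $u:T\to SO(m+1)$ be smooth. We define
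\begin{equation}\label{eq:M}
M(\Sigma,u):=(\Sigma^\circ\times T)\cup_{\hat u}(\Sigma^\circ\times T),\qquad\mbox{where } \hat u(x,y):=(u(y)x,y)
\end{equation}
identifies the two boundaries $S^m\times T$. This is a smooth bundle over $T$ whose fiber is $\Sigma\#(-\Sigma)$. Recall that the group of homotopy $10$-spheres is $\Theta_{10}\cong\Z_6$.

\begin{thm}\label{thm:metrics}
Let $\Sigma\in\Theta_{10}$ have order three. There is a nonnegatively curved Alexandrov space $Y$, homeomorphic to $S^{10}$ and smooth outside one conical point, with the following property. For every $k$ and every smooth $u:T^k\to SO(10)$, the manifold $M(\Sigma,u)$ has metrics $g_\delta$ with $\sec\geq-C\delta$ which converge to $Y\times T^k$ as $\delta\to0$, with volumes bounded away from zero.
\end{thm}

To state the obstruction, we regard the unit quaternions $S^3$ as a subgroup of $SO(4)\subset SO(10)$ by left multiplication. A map $u:T^k\to S^3$ pulls the generator of $H^3(S^3;\Z)$ back to an alternating $3$-form $\omega_u$ on $\Z^k$. We call $\omega_u$ {\em nondegenerate mod $3$} if $\omega_u(v,\cdot,\cdot)\not\equiv0 \pmod 3$ for all $v\in\Z^k\setminus3\Z^k$.

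\begin{thm}\label{thm:obstruction}
Let $\Sigma\in\Theta_{10}$ have order three, let $k\geq6$, and let $u:T^k\to S^3$ be a smooth map for which $\omega_u$ is nondegenerate mod $3$. Then $M(\Sigma,u)$ has no metric of nonnegative Ricci curvature.
\end{thm}

The simplest case is $k=6$ and $\omega_u=dy_1\w dy_2\w dy_3+dy_4\w dy_5\w dy_6$.

Two ingredients of our proof are due to \cite{GQTT}, which builds on the positively curved exotic spheres of \cite{HLY}: a path of positively curved metrics from the round metric to its pullback by an exotic diffeomorphism, and a neck along which this path is traversed. We include proofs of both. The new geometric step is Lemma~\ref{lem:twist}. It shows that a cone over a small round sphere can be twisted over the torus, arbitrarily close to its tip, at an arbitrarily small cost in curvature. We then insert an exotic disk on each side of the twist, so that the twist can no longer be undone.

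Our examples have infinite fundamental group, and the curvature of $g_\delta$ is not uniformly bounded above. We do not know the answer for finite fundamental groups, under two-sided curvature bounds, or in dimensions $4\leq n\leq15$.

\section{Construction of metrics}\label{sec:construction}

This section contains the construction behind Theorem~\ref{thm:metrics}. It works in any dimension.

We write $g_0$ for the unit round metric on $S^m$, $m\geq2$, and $g_T$ for the standard flat metric on $T$. For an orientation preserving diffeomorphism $\phi$ of $S^m$, let $\Sigma_\phi^\circ$ be obtained by attaching a collar $[0,1]\times S^m$ to a disk $D^{m+1}$ via $(0,x)\mapsto\phi(x)$. Filling its boundary $\{1\}\times S^m$ with a second disk gives the twisted sphere $\Sigma_\phi$. Note that $M(\Sigma_\phi,u)$ is the union of two copies of $D^{m+1}\times T$ along the map
\[
(x,y)\longmapsto\bigl(\phi(u(y)\phi^{-1}(x)),y\bigr).
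\]
This map extends radially to a homeomorphism of $D^{m+1}\times T$. Hence $M(\Sigma_\phi,u)$ is homeomorphic to $S^{m+1}\times T$ by a map which commutes with the projections to $T$.

We call $\phi$ {\em admissible} if $\phi^*g_0$ and $g_0$ are joined by a smooth path of positively curved metrics. If $\phi$ is admissible, then so are $\phi^{-1}$ and every diffeomorphism isotopic to $\phi$.

\begin{thm}\label{thm:sufficient}
Let $\phi$ be admissible. There is a nonnegatively curved Alexandrov space $Y$, homeomorphic to $S^{m+1}$ and smooth outside one conical point, such that for every smooth $u:T\to SO(m+1)$ the following holds. There are constants $C,v_0>0$ and metrics $g_\delta$ on $M(\Sigma_\phi,u)$, $0<\delta<\frac14$, with
\[
\sec\geq-C\delta,\qquad \vol\geq v_0,
\]
which converge to $Y\times T$ in the Gromov--Hausdorff sense as $\delta\to0$.
\end{thm}

The proof needs three lemmas. The first is a curvature estimate, which we will use again in Section~\ref{sec:quaternions}. Let $(B,g_B)$ be a Riemannian manifold, $r$ a positive function on $B$, and $A$ a $1$-form on $B$ with values in $\mathfrak{so}(l+1)$. Let $F:=dA+A\w A$, and let $\nabla F$ be its covariant derivative with respect to $g_B$ and $d+A$. On $B\times S^l$ we consider the metric
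\begin{equation}\label{eq:connection}
g=g_B+r^2|dx+Ax|^2,\qquad x\in S^l\subset\R^{l+1}.
\end{equation}
The projection to $B$ is a Riemannian submersion, and we identify horizontal vectors with their images. Given horizontal vectors $X,X'$, vertical vectors $U,U'$ and an orthonormal basis $(e_i)$ of the horizontal space, we put $W_i:=\lb X,e_i\rb U'-\lb X',e_i\rb U$ and
\[
N_0:=|X\w X'|,\qquad N_1:=\Bigl(\sum_i|W_i|^2\Bigr)^{1/2},\qquad N_2:=|U\w U'|.
\]
All norms are taken with respect to $g$, so that $|(X+U)\w(X'+U')|^2=N_0^2+N_1^2+N_2^2$. We denote the unnormalized curvatures of $g$ and $g_B$ by $K$ and $K^B$.

\begin{lem}\label{lem:curvature}
There is a constant $C$, depending only on $l$ and $\dim B$, such that
\[
K(X+U,X'+U')\geq K^B(X,X')-\frac1r\sum_{i,j}\nabla^2r(e_i,e_j)\lb W_i,W_j\rb+\frac{1-|dr|^2}{r^2}N_2^2-C\mathcal E,
\]
where
\begin{align*}
\mathcal E:={}&r^2|F|^2(N_0^2+N_1^2+N_2^2)+|F|N_0N_2+|dr||F|N_1N_2\\
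&+N_0\sum_i\bigl(r|\nabla_{e_i}F|+|dr(e_i)||F|\bigr)|W_i|.
\end{align*}
\end{lem}

\begin{proof}
Let $\xi:=\nabla r/r$. The fibers are umbilic with second fundamental form $-\lb\cdot,\cdot\rb\xi$, and the integrability tensor is $\cA_XX'=-\frac12F(X,X')x$. Thus $|\cA|\leq Cr|F|$. For horizontal $Z$ and vertical $W$, O'Neill's equations (\cite[Theorem~9.28]{Be}) read
\begin{align}
R(X\w X',X\w X')&=K^B(X,X')-3|\cA_XX'|^2,\label{eq:R1}\\
R(U\w U',U\w U')&=r^{-2}(1-|dr|^2)|U\w U'|^2,\label{eq:R2}\\
R(U\w U',W\w Z)&=\lb U',W\rb\lb\cA_\xi U,Z\rb-\lb U,W\rb\lb\cA_\xi U',Z\rb,\label{eq:R3}\\
R(X\w U,X'\w U')&=-\tfrac1r\nabla^2r(X,X')\lb U,U'\rb+\lb\cA_XU',\cA_{X'}U\rb-\tfrac12\lb F(X,X')U,U'\rb,\label{eq:R4}
\end{align}
and, {\em provided that $Z$ lies in the span of $X$ and $X'$},
\begin{equation}\label{eq:R5}
R(X\w X',Z\w W)=-\tfrac12\bigl\lb(\nabla_ZF+3\lb\xi,Z\rb F)(X,X')x,W\bigr\rb.
\end{equation}
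We write $(X+U)\w(X'+U')=\sigma_0+\sigma_1+\sigma_2$, where
\[
\sigma_0=X\w X',\qquad\sigma_1=X\w U'-X'\w U=\sum_ie_i\w W_i,\qquad\sigma_2=U\w U',
\]
and estimate the six terms $R(\sigma_a,\sigma_b)$.

The terms $R(\sigma_0,\sigma_0)$ and $R(\sigma_2,\sigma_2)$ are given by (\ref{eq:R1}) and (\ref{eq:R2}), and (\ref{eq:R3}) shows that $|R(\sigma_1,\sigma_2)|\leq C|dr||F|N_1N_2$.

In $R(\sigma_1,\sigma_1)$, the first summand of (\ref{eq:R4}) gives the Hessian term of the lemma, and the second contributes at most $Cr^2|F|^2N_1^2$. The third is skew in $X,X'$ and in $U,U'$. Writing $\sigma_1=X\w U'-X'\w U$, we see that it contributes $\pm\lb F(X,X')U,U'\rb$, which is at most $C|F|N_0N_2$ in absolute value.

By the Bianchi identity, $R(\sigma_0,\sigma_2)=R(X\w U,X'\w U')-R(X\w U',X'\w U)$. The Hessian terms cancel, so $|R(\sigma_0,\sigma_2)|\leq C(|F|+r^2|F|^2)N_0N_2$.

Finally, (\ref{eq:R5}) applies to both summands of $X\w U'-X'\w U$. Its right hand side is bilinear in $(Z,W)$, and $X\otimes U'-X'\otimes U=\sum e_i\otimes W_i$. Hence
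\[
R(\sigma_0,\sigma_1)=-\tfrac12\sum_i\bigl\lb(\nabla_{e_i}F+3\lb\xi,e_i\rb F)(X,X')x,W_i\bigr\rb.
\]
Since the fiber has radius $r$, this is bounded by a multiple of the last term of $\mathcal E$.
\end{proof}

Below we use metrics of the form $p(r)^{-2}dr^2+r^2h$. If $t$ denotes arclength in the $r$-direction and a prime denotes $d/dt$, then $r'=p$. Hence such a metric is nonnegatively curved if $h$ has constant curvature one and $p$ is nonincreasing with $0<p\leq1$. For a constant $c$ we call $c^{-2}dr^2+r^2g_0$ the {\em cone of slope $c$}.

The next lemma is the heart of the construction. Twisting by a rotation which depends on a parameter is also used, for the Ricci curvature, in \cite{BNS}.

\begin{lem}\label{lem:twist}
Let $0<c\leq\frac14$, and let $u:T\to SO(m+1)$ be smooth. There is a constant $C$ with the following property. For $0<\delta<1$ and $r_0:=\delta e^{-1/\delta}$, there is a metric
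\[
g=p(r)^{-2}dr^2+g_T+r^2|dx+Ax|^2,\qquad c\leq p\leq2c,
\]
on $[r_0,\delta]\times T\times S^m$ with $\sec\geq-C\delta$, which equals
\[
(2c)^{-2}dr^2+g_T+r^2|dx|^2\ \mbox{ near }r=r_0,\qquad c^{-2}dr^2+g_T+r^2|d(ux)|^2\ \mbox{ near }r=\delta.
\]
\end{lem}

\begin{proof}
Fix smooth functions $P,\chi$ on $[0,1]$ as follows. The function $P$ is nonincreasing, equals $2c$ near $0$ and $c$ near $1$, and has negative derivative on $[\frac14,\frac34]$. The function $\chi$ equals $0$ on $[0,\frac14]$ and $1$ on $[\frac34,1]$. We put
\[
\tau:=\delta\log(r/r_0)\in[0,1],\qquad p:=P(\tau),\qquad\alpha:=u^{-1}du,\qquad A:=\chi(\tau)\alpha.
\]
Since $|dx+\alpha x|=|d(ux)|$, the metric has the stated form at both ends. It is of the type (\ref{eq:connection}) over the flat base $B$ with metric $dt^2+g_T$. We choose $e_0=\partial_t$, and $e_1,\ldots,e_k$ tangent to $T$. Then $|dr|=p\leq\frac12$, $\nabla^2r=r''dt^2$, and
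\[
\tau'=\frac{\delta p}{r},\qquad r''=\frac{dP}{d\tau}\,\frac{\delta p}{r}\leq0,\qquad F=\chi'\,dt\w\alpha+(\chi^2-\chi)\,\alpha\w\alpha .
\]
If $\tau\notin[\frac14,\frac34]$, then $F$ vanishes near the point, and Lemma~\ref{lem:curvature} gives $\sec\geq0$.

Now let $\tau\in[\frac14,\frac34]$. In what follows, all constants are independent of $\delta$. There is a $\kappa>0$ with $-r''/r\geq\kappa\delta/r^2$. Moreover, $|\chi'|\leq C\delta/r$ and $|\chi''|\leq C\delta/r^2$. Since $r\leq\delta$, we have $1\leq\delta/r$, and therefore
\[
|F|\leq\frac{C\delta}{r},\qquad|\nabla_{e_0}F|\leq\frac{C\delta}{r^2},\qquad|\nabla_{e_i}F|\leq\frac{C\delta}{r}\ \mbox{ and }\ dr(e_i)=0\quad\mbox{for }i\geq1.
\]
Consider an orthonormal pair of vectors, so that $N_0^2+N_1^2+N_2^2=1$, and let $a:=|W_0|/r$ and $b:=N_2/r$. The first term of $\mathcal E$ is at most $C\delta^2$, and the second and third are at most $C\delta b$. In the last term, the summand with $i=0$ is at most $C\delta a$, and the others are at most $C\delta$. Thus Lemma~\ref{lem:curvature} yields
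\[
\sec\geq\kappa\delta a^2+\tfrac12b^2-C\delta(1+a+b)\geq-\Bigl(C+\frac{C^2}{4\kappa}+\frac{C^2}{2}\Bigr)\delta .\qedhere
\]
\end{proof}

The third lemma is \cite[Lemma~4.1]{GQTT}, in the form that we need.

\begin{lem}\label{lem:neck}
Let $h_s$, $0\leq s\leq1$, be a smooth path of positively curved metrics on $S^m$. There is a $c_0>0$ such that for every sufficiently large $\Lambda$ there is a smooth family of metrics $\bar h_r$, $r>0$, with the following properties. We have $\bar h_r=h_0$ for $r\leq1$ and $\bar h_r=h_1$ for $r\geq\Lambda$, and for $0<c\leq c_0$ the metric
\[
(c/r)^{-2}dr^2+r^2\bar h_r
\]
is positively curved on $[1,\Lambda]\times S^m$.
\end{lem}

\begin{proof}
Let $\kappa>0$ be a lower bound for the curvatures of the $h_s$, and let $c_0^2:=\kappa/8$. Choose a smooth $\zeta:\R\to[0,1]$ which equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, and let $\bar h_r:=h_{\zeta(\log r/\log\Lambda)}$. Put $E:=\frac12\bar h_r^{-1}\,r\partial_r\bar h_r$. Measured with $\bar h_r$, the tensors $E$, $r\partial_rE$ and $\nabla E$ are all $O(1/\log\Lambda)$.

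Let $\mu:=r'/r=c/r^2$, so that $\mu'=-2\mu^2$. The level sets of $r$ have shape operator $S=\mu(I+E)$. For large $\Lambda$, the radial curvature operator is
\[
-S'-S^2=\mu^2(I-r\partial_rE-E^2)\geq\tfrac12\mu^2I.
\]
Let $X,X'$ be orthonormal and tangent to a level set. By the Gauss and Codazzi equations, and since $r\geq1$,
\[
K(X,X')\geq\frac{\kappa}{r^2}-4\mu^2\geq\frac{\kappa}{2r^2},\qquad|R(X\w X',X\w\partial_t)|\leq\frac{C\mu}{r\log\Lambda},
\]
with $C$ independent of $c$ and $\Lambda$. Every plane has an orthonormal basis $X$, $aX'+b\partial_t$. Its curvature is at least
\[
\frac\kappa2\Bigl(\frac ar\Bigr)^2+\frac12(\mu b)^2-\frac{2C}{\log\Lambda}\Bigl|\frac ar\Bigr||\mu b|,
\]
which is positive once $\Lambda$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sufficient}]
We apply Lemma~\ref{lem:neck} to a path from $\phi^*g_0$ to $g_0$ and to the reverse path, with the same $c_0\leq\frac12$ and $\Lambda>1$. Denote the resulting families by $h^-_r$ and $h^+_r$, respectively, and let $c:=c_0/(4\Lambda)$. The metric $g_\delta$ is assembled from three pieces.

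{\em The inner piece.} Choose a smooth nonincreasing function $p_-$ on $[0,\infty)$ which equals $1$ near $0$, $c_0/r$ on $[1,\Lambda]$, and $2c$ for $r\geq2\Lambda$. The metric $p_-^{-2}dr^2+r^2h_r^-$ is nonnegatively curved. Near $r=0$ it is Euclidean in the coordinates $r\phi(x)$, and for $r\geq2\Lambda$ it is the cone of slope $2c$. We truncate it at $r=4\Lambda$ and multiply lengths by $r_0/(4\Lambda)$, where $r_0=\delta e^{-1/\delta}$. This gives a nonnegatively curved metric on $\Sigma_\phi^\circ$ which near the boundary is the part $r\leq r_0$ of the cone of slope $2c$. We take its product with $T$.

{\em The middle piece} is $[r_0,\delta]\times T\times S^m$ with the metric of Lemma~\ref{lem:twist}.

{\em The outer piece.} Choose a smooth positive nonincreasing function $p_+$ on $(0,2\Lambda]$ which equals $c$ for $r\leq\frac14$ and $c/(2r)$ on $[1,\Lambda]$. The metric $p_+^{-2}dr^2+r^2h^+_r$ is nonnegatively curved. For $r\geq\Lambda$ it has the form $dt^2+r(t)^2\phi^*g_0$ with $r$ concave and $0<r'<1$. Continue $r(t)$ as a smooth concave function until it vanishes, with $r'=-1$ near the endpoint. This closes the metric with a smooth nonnegatively curved disk, attached by $\phi$. Let $Y$ be the metric completion of the result. It is homeomorphic to $S^{m+1}$, and it has one singular point, near which it is the cone of slope $c$. Removing the neighborhood $r<\delta$ of this point leaves a copy $Y_\delta$ of $\Sigma_\phi^\circ$. The outer piece is $Y_\delta\times T$.

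We glue the inner piece to the middle piece by the identity, and the middle piece to the outer piece by $\hat u$. By Lemma~\ref{lem:twist}, the metrics fit together smoothly. The result is a metric $g_\delta$ on $M(\Sigma_\phi,u)$ with $\sec\geq-C\delta$, and its volume is at least $v_0:=\vol(Y_{1/4}\times T)$.

It remains to prove convergence. Let $H:=\partial Y_\delta\times T$. In both $M(\Sigma_\phi,u)$ and $Y\times T$, every point outside the outer piece is joined to $H$ by a radial curve of length at most $\delta/c$, and the projection to $T$ does not increase distances. Two points of $H$ over $y_1,y_2\in T$ can be joined within $H$ by a curve of length at most $d_T(y_1,y_2)+\pi\delta$. So in either space, a curve between two points of the outer piece can be replaced by a curve in the outer piece which is longer by at most $\pi\delta$: we replace the part between its first and last intersection with $H$. Hence the Gromov--Hausdorff distance between the two spaces is $O(\delta)$. In particular $Y\times T$, and thus $Y$, is a nonnegatively curved Alexandrov space.
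\end{proof}

\section{Necessary conditions for nonnegative Ricci curvature}\label{sec:necessary}

By the splitting theorem, a closed manifold with nonnegative Ricci curvature has a finite cover which is diffeomorphic to the product of a simply connected manifold and a torus (\cite{CG}; see also \cite{Wi}). Our examples are distinguished by a $3$-torsion invariant, so we need control of the degree of the cover. We obtain it by splitting off only one circle.

\begin{thm}\label{thm:necessary}
Let $M$ be a closed manifold homotopy equivalent to $S^{2j}\times T^k$, where $k>j\geq1$, and let $p$ be an odd prime. If $M$ has a metric of nonnegative Ricci curvature, then $M$ has a connected cover of degree prime to $p$ which is diffeomorphic to a product $M'\times S^1$.
\end{thm}

The proof rests on a standard fact about transformation groups.

\begin{lem}\label{lem:rank}
Let $p$ be an odd prime. A finite abelian $p$-group $\Phi$ which acts effectively by isometries on a closed Riemannian manifold $S\simeq S^{2j}$ is generated by $j$ elements.
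\end{lem}

\begin{proof}
The Euler characteristic of the fixed point set is congruent to $\chi(S)=2$ modulo $p$, so there is a fixed point. The isotropy representation embeds $\Phi$ into $O(2j)$. Since $\Phi$ is abelian of odd order, $\R^{2j}$ is a sum of planes on which $\Phi$ acts by rotations. Thus $\Phi$ is a finite subgroup of a torus of dimension $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:necessary}]
By \cite{CG}, the universal cover of $M$ is isometric to the product of a closed simply connected manifold $S$ and a Euclidean space, and its isometries preserve this splitting. Here $S\simeq S^{2j}$, so the Euclidean factor is $\R^k$. The deck group $\Z^k$ acts through homomorphisms $\rho:\Z^k\to\mathrm{Isom}(S)$ and $\tau:\Z^k\to\mathrm{Isom}(\R^k)$. The kernel of $\tau$ is finite, hence trivial, and its image is a crystallographic group. By Bieberbach's theorem the image contains a lattice of translations. Being abelian, it is itself a lattice of translations.

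Let $G$ be the closure of $\rho(\Z^k)$. It is a compact abelian Lie group, so $G=G_0\times\Phi\times\Phi'$, where $G_0$ is a torus, $\Phi$ is a finite $p$-group, and $\Phi'$ is finite of order $d$ prime to $p$. The induced homomorphism $\Z^k\to\Phi$ is onto, and $\Phi$ is generated by fewer than $k$ elements by Lemma~\ref{lem:rank}. By the elementary divisor theorem, $\Z^k$ has a basis $v_1,\ldots,v_k$ such that $v_1$ maps to the identity of $\Phi$. Then $\rho(dv_1)=\exp\xi$ for some $\xi$ in the Lie algebra of $G_0$.

Let $\Gamma\subset\Z^k$ be the subgroup of index $d$ with basis $dv_1,v_2,\ldots,v_k$, and let $y_1,\ldots,y_k$ be the coordinates on $\R^k$ dual to the image of this basis under $\tau$. Since $G$ is abelian, the diffeomorphism
\[
S\times\R^k\longrightarrow S\times\R^k,\qquad(z,y)\longmapsto(\exp(-y_1\xi)z,y),
\]
commutes with $v_2,\ldots,v_k$. It conjugates $dv_1$ to the map which is the identity on $S$ and the unit translation in $y_1$. Hence $(S\times\R^k)/\Gamma$ is diffeomorphic to $M'\times S^1$, where $M'=(S\times\R^{k-1})/\Z^{k-1}$.
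\end{proof}

\section{Quaternions and exotic diffeomorphisms}\label{sec:quaternions}

Here we recall a description of the homotopy $10$-spheres of order three, and we show that Theorem~\ref{thm:sufficient} applies to them.

Let $S^3\subset\HH$ act orthogonally on $S^m$. We call a smooth map $\theta:S^m\to S^3$ {\em equivariant} if $\theta(q\cdot x)=q\theta(x)q^{-1}$ for all $q$ and $x$. In this case
\[
\hat\theta(x):=\theta(x)\cdot x
\]
is a diffeomorphism with inverse $x\mapsto\theta(x)^{-1}\cdot x$. Equivariant homotopies of $\theta$ induce isotopies of $\hat\theta$.

We use the following result of L.~Speran\c ca (\cite[Theorem~1]{Sp}). For its formulation in terms of two disks, see also \cite[Lemma~2.4, Proposition~3.1 and Section~5]{Ga}.

\begin{thm}[Speran\c ca]\label{thm:speranca}
Let $S^3$ act on $S^9\subset\R^3\oplus\HH\oplus\mathrm{Im}\,\HH$ by $q\cdot(z,w,x)=(z,qw,qxq^{-1})$. There is an equivariant map $\theta:S^9\to S^3$ such that $\Sigma_{\hat\theta}$ has order three in $\Theta_{10}$.
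\end{thm}

The next proposition is due to Galaz-Garc\'ia, Qian, Tadman and Tuschmann. They prove it on $S^6$ in \cite[Proposition~3.3]{GQTT}, and extend their construction to other representations in \cite[Section~7]{GQTT}. Our proof follows their approach and that of \cite{HLY}, but it avoids gluing. As in \cite{HLY}, and as in \cite[Theorem~2.1]{ST} for disk bundles, the metrics are quotients of metrics whose curvature is controlled only on horizontal planes.

\begin{prop}\label{prop:path}
Let $S^3$ act orthogonally on $S^m$, $m\geq3$, with a fixed point $o$. If $\theta:S^m\to S^3$ is equivariant and $\theta(o)=1$, then $\hat\theta$ is admissible.
\end{prop}

\begin{proof}
Moving points along meridians towards $o$ gives an equivariant homotopy of $\theta$. So we may assume that $\theta=1$ outside the ball of radius $\frac12$ about $-o$. Let $B_1$ be the closed ball of radius $1$ about $-o$.

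We will choose a rotationally symmetric metric $g_B=dt^2+f(t)^2g_{S^{m-1}}$, $0\leq t\leq\ell$, on $S^m$, with $t=0$ at $-o$ and $g_B=g_0$ on $B_1$, together with a positive function $r=r(t)$. For $0\leq s\leq1$ consider
\[
G_{r,s}:=g_B+r^2|dq+s\,\theta^{-1}d\theta\,q|^2\qquad\mbox{on }S^m\times S^3.
\]
By equivariance, the free action $q'\star(x,q):=(q'\cdot x,q'q)$ is isometric. We identify its quotient with $S^m$ via $(x,q)\mapsto q^{-1}\cdot x$, and denote the quotient metric by $g_{r,s}$. The map $(x,q)\mapsto(x,\theta(x)q)$ commutes with this action, pulls $G_{r,0}$ back to $G_{r,1}$, and induces $\hat\theta^{-1}$ on the quotient. Thus
\begin{equation}\label{eq:pullback}
g_{r,1}=(\hat\theta^{-1})^*g_{r,0}.
\end{equation}
It therefore suffices to choose $f$ and $r$ so that all $g_{r,s}$ are positively curved and $g_{r,0}$ is joined to $g_0$ through positively curved metrics.

{\em Step 1: the ball $B_1$.} Suppose that $r=\eps+\eps^3\psi$, where $\psi\geq0$ is independent of $\eps$ and $\psi'=-\Gamma\sin t$ on $[0,1]$, for a constant $\Gamma>0$. For small $\eps$ we then have, on $B_1$,
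\[
\eps\leq r\leq2\eps,\qquad|dr|\leq\eps^2,\qquad-\frac{\nabla^2r}{r}=\frac{\eps^3\Gamma\cos t}{r}\,g_0\geq\frac{\Gamma\eps^2}{4}\,g_0.
\]
The curvature of the connection $s\,\theta^{-1}d\theta$ and its covariant derivative are bounded in terms of $\theta$ alone. Put $n_1:=\eps N_1$ and $n_2:=N_2/\eps$. By Lemma~\ref{lem:curvature}, the curvature of $G_{r,s}$ over $B_1$ satisfies
\[
K\geq N_0^2+\frac\Gamma4n_1^2+\frac18n_2^2-C_1(n_1^2+N_0n_1)-C_1\eps(N_0^2+n_1^2+n_2^2),
\]
where $C_1$ depends only on $\theta$. We fix $\Gamma:=2C_1^2+4C_1+1$. Then $K\geq(\frac18-C_1\eps)(N_0^2+n_1^2+n_2^2)$. By O'Neill's formula, $g_{r,s}$ is positively curved on $B_1$ for all $s$, if $\eps$ is small.

{\em Step 2: choice of $f$ and $\psi$.} Let $L$ be such that $|\xi\cdot x|\leq L|\xi|$ for all $\xi\in\mathrm{Im}\,\HH$ and $x\in S^{m-1}$. Choose $a,\eta\in(0,\frac12)$ with
\[
2L^2\Gamma a<1-a^2,\qquad4L^2\Gamma\eta^3<a.
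\]
Choose $f$ on an interval $[0,\ell]$ such that $f=\sin t$ on $[0,\frac\pi2]$, $f''<0$ on $(0,\ell)$, $g_B$ is a smooth round cap near $t=\ell$, and $f'>-a/2$ wherever $f\geq\eta$. To do so, continue $\sin t$ as a strictly concave function with derivative in $(-a/2,0)$ until it vanishes, and round off the tip inside the region $f<\eta$. Then $f\leq1$, and $g_B$ is positively curved.

Let $b:[0,\ell]\to[0,1]$ be smooth and nondecreasing with $b=\sin t$ on $[0,1]$. Let $\zeta$ be smooth with $\zeta=0$ on $(-\infty,-a]$, $\zeta=1$ on $[-a/2,\infty)$, and $0\leq\dot\zeta\leq4/a$. Define $\psi$ by
\[
\psi'=-\Gamma\,b\,\zeta(f'),\qquad\psi(\ell)=0.
\]
Then $\psi$ is as required in Step~1, and it vanishes near $\ell$. We claim that on $(0,\ell)$
\begin{equation}\label{eq:psi}
L^2f^3\psi''<-f'',\qquad2L^2f^3f'\psi'<1-f'^2.
\end{equation}
Indeed, $\psi''\leq\Gamma\dot\zeta(f')|f''|$, and $\dot\zeta(f')$ vanishes unless $f<\eta$. This gives the first inequality. Also, $f'\psi'\leq0$ unless $-a<f'<0$, and in that case $f'\psi'\leq\Gamma a$. This gives the second.

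{\em Step 3: the case $s=0$.} Let $r=\eps+\lambda\eps^3\psi$ with $0\leq\lambda\leq1$, and let $\eps$ be so small that $|dr|\leq1$. We show that $g_{r,0}$ is positively curved everywhere. Since $r\geq\eps$, (\ref{eq:psi}) implies
\begin{equation}\label{eq:r}
-\frac{f''}{f}-\frac{L^2f^2}{r^2}\,\frac{r''}{r}>0,\qquad\frac{1-f'^2}{f^2}-\frac{2L^2f^2}{r^2}\,\frac{f'r'}{fr}>0.
\end{equation}
For $0<t<\ell$, a vector orthogonal to the $\star$-orbit has the form $\beta\partial_t+v+Qv$. Here $v$ is tangent to $S^{m-1}$, and $Q$ is a linear map into the tangent space of $S^3$ with $\|Q\|\leq Lf/r$ in the metric $G_{r,0}$. A plane of such vectors has a basis $v_1+Qv_1$, $\beta\partial_t+v_2+Qv_2$, with $v_1\neq0$, and with $\beta\neq0$ or $v_1\w v_2\neq0$. In the notation of Lemma~\ref{lem:curvature}, with $e_0=\partial_t$,
\[
|W_0|^2\leq\|Q\|^2\beta^2|v_1|^2,\qquad\sum_{i\geq1}|W_i|^2\leq2\|Q\|^2|v_1\w v_2|^2.
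\]
The Hessian of $r$ has the eigenvalue $r''$ on $\partial_t$ and $f'r'/f$ on its complement, and $\mathcal E=0$. Hence
\[
K\geq-\frac{f''}{f}\beta^2|v_1|^2-\frac{r''}{r}|W_0|^2+\frac{1-f'^2}{f^2}|v_1\w v_2|^2-\frac{f'r'}{fr}\sum_{i\geq1}|W_i|^2,
\]
which is positive by (\ref{eq:r}). At the two poles we have $\nabla^2r\leq0$, and the planes in question are tangent to $S^m$, so again $K>0$. O'Neill's formula now shows that $g_{r,0}$ is positively curved.

{\em Step 4: the path.} Let $r=\eps+\eps^3\psi$. Outside $B_1$ the metric $g_{r,s}$ does not depend on $s$, so Steps~1 and~3 show that all $g_{r,s}$ are positively curved. Decreasing $\lambda$ joins $g_{r,0}$ to $g_{\eps,0}$. The latter is a Cheeger deformation of $g_B$ (\cite{Ch}), so increasing the constant radius to infinity joins it to $g_B$ through positively curved metrics. Finally, linear interpolation from $f$ to $\frac\ell\pi\sin(\pi t/\ell)$ preserves positive curvature and ends at a round metric. Reparametrizing $t$ and rescaling, we arrive at $g_0$.

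By (\ref{eq:pullback}) and the pullback of this last path, $g_0$ is joined to $(\hat\theta^{-1})^*g_0$. So $\hat\theta^{-1}$, and hence $\hat\theta$, is admissible.
\end{proof}

\begin{cor}\label{cor:admissible}
Each element of order three in $\Theta_{10}$ has the form $\Sigma_\phi$ with $\phi$ admissible.
\end{cor}

\begin{proof}
The action in Theorem~\ref{thm:speranca} has a fixed point $o$, and $\theta(o)=\pm1$ by equivariance. Replacing $\theta$ by $-\theta$ changes $\hat\theta$ by an element of $SO(10)$, so we may assume that $\theta(o)=1$. Then $\hat\theta^{\pm1}$ are admissible by Proposition~\ref{prop:path}, and they represent the two elements of order three.
\end{proof}

\section{Bundles without nonnegative curvature}\label{sec:bundles}

We now show that the manifolds of Theorem~\ref{thm:obstruction} do not satisfy the conclusion of Theorem~\ref{thm:necessary}. Throughout, $\Sigma\in\Theta_{10}$ has order three, and $u$ takes values in $S^3\subset SO(10)$.

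A framing means a stable framing, and we identify the framed bordism ring with the stable stems $\pi_*^s$. We need the following classical facts (\cite{KM}, \cite{To}).
\begin{enumerate}
\item $\pi_1^s\cong\pi_2^s\cong\Z_2$ and $\pi_{13}^s\cong\Z_3$. The inclusion $S^3\subset SO$ generates $\pi_3(SO)$, and its image $\nu$ under the $J$-homomorphism generates $\pi_3^s$.
\item Every oriented homotopy $10$-sphere has a framing, which is unique because $\pi_{10}(SO)=0$. The resulting homomorphism $\Theta_{10}\to\pi_{10}^s$ is an isomorphism.
\item The $3$-primary parts of $\pi_3^s$ and $\pi_{10}^s$ are generated by classes $\alpha_1$ and $\beta_1$ with $\alpha_1\beta_1\neq0$. Hence $\nu[\Sigma]$ generates $\pi_{13}^s$.
\end{enumerate}

We also use two standard constructions. First, suppose that closed framed manifolds $X_1,X_2$ contain a common compact submanifold of codimension zero on which the framings agree. Removing its interior from both and gluing the remainders gives a framed manifold which represents $[X_1]-[X_2]$. Second, let $(X,\cF)$ be closed and framed, let $h:X\to S^i$ be smooth with regular fiber $Z$, and let $\gamma:S^i\to SO$. Twisting $\cF$ by $\gamma\circ h$ changes the bordism class as follows:
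\begin{equation}\label{eq:twist}
[X,\cF\cdot(\gamma\circ h)]=[X,\cF]\pm J(\gamma)[Z].
\end{equation}
Indeed, after a homotopy the twist is supported in a tube $Z\times D^i$, and the first construction applies to $X$ and $Z\times S^i$.

The product $\nu[\Sigma]$ in the next proposition is an instance of the pairing studied by Bredon in \cite{Br}.

\begin{prop}\label{prop:bordism}
Let $u:T^3\to S^3$ have degree $d$. Then $N:=M(\Sigma,u)$ can be framed, and every framing of $N$ represents $\pm d\,\nu[\Sigma]\in\pi_{13}^s$. Moreover, $M(\Sigma,u)$ can be framed for every $k$ and every $u:T^k\to S^3$.
\end{prop}

\begin{proof}
Let $k$ be arbitrary at first. Take two copies $X_1,X_2$ of $\Sigma\times T$, and identify the submanifolds $D^{10}\times T$ of both by $\hat u(x,y)=(u(y)x,y)$. Removing the interiors and gluing gives $M(\Sigma,u)$. Let $\cF$ be a product framing of $\Sigma\times T$ which is standard on $D^{10}$. Along $\{0\}\times T$ the derivative of $\hat u$ is $u\oplus\mathrm{Id}$. So, up to homotopy, $\hat u$ carries $\cF$ to the framing obtained from $\cF$ by twisting with $u$, and the latter is defined on all of $X_2$. Hence $M(\Sigma,u)$ can be framed.

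Now let $k=3$. A regular fiber of $\Sigma\times T^3\to T^3\to S^3$ consists of copies of $\Sigma$, whose number counted with signs is $d$. By (\ref{eq:twist}), the framing just constructed represents $\pm d\,\nu[\Sigma]$.

It remains to show that the class depends only on the orientation. Two framings with the same orientation differ by a map $N\to SO$, and $N$ is homeomorphic to $S^{10}\times T^3$ over $T^3$. The suspension of a product of spheres is the wedge of the suspensions of the smash products of its factors. Therefore, every map $N\to SO$ is homotopic to a pointwise product of maps $\gamma\circ h$. Here $h:N\to S^i$ is the projection to the smash product of some of the four factors of $S^{10}\times S^1\times S^1\times S^1$, and $\gamma\in\pi_i(SO)$. The possible values of $i$ are $1,2,3,10,11,12,13$, and by Bott periodicity only $i=1,3,11$ can contribute.

We apply (\ref{eq:twist}) to these maps one at a time. If $i=1$, then $J(\gamma)\in\pi_1^s$, and if $i=11$, then $[Z]\in\pi_2^s$. In both cases $J(\gamma)[Z]$ is $2$-torsion, so it vanishes in $\pi_{13}^s\cong\Z_3$. If $i=3$, then $Z$ is a fiber of $N\to T^3$. This is the standard sphere $\Sigma\#(-\Sigma)$, so $[Z]=0$. Thus the class of $N$ does not change.
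\end{proof}

\begin{prop}\label{prop:nocircle}
Let $u:T^k\to S^3$ be such that $\omega_u$ is nondegenerate mod $3$. Then $M(\Sigma,u)$ is not diffeomorphic to a product $M'\times S^1$.
\end{prop}

\begin{proof}
Suppose that $M:=M(\Sigma,u)=M'\times S^1$. The projection $M\to T^k$ identifies $\pi_1(M)$ with $\Z^k$. The class $v_1$ of the circle factor generates a direct summand, so it extends to a basis $v_1,\ldots,v_k$. By nondegeneracy we may order the basis so that $d:=\omega_u(v_1,v_2,v_3)$ is not divisible by $3$. Let $T'\subset T^k$ be the subtorus spanned by $v_1,v_2,v_3$, and consider the submersion
\[
h:M\longrightarrow T^k\longrightarrow T^k/T'.
\]
Its fiber $N:=h^{-1}(0)$ is $M(\Sigma,u|_{T'})$, and $u|_{T'}$ has degree $\pm d$. By Proposition~\ref{prop:bordism}, no framing of $N$ is null-bordant.

On the other hand, $M$ can be framed, hence so can $M'$ and $W:=M'\times D^2$. The map $h$ sends $v_1$ to the trivial class, and its target is aspherical. Thus $h$ extends from $M=\partial W$ to a smooth map on $W$, which we may take transverse to $0$. The preimage of $0$ has trivial normal bundle in $W$, so it is a compact framed manifold with boundary $N$. This is a contradiction.
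\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}--\ref{thm:obstruction}]
Theorem~\ref{thm:metrics} follows from Theorem~\ref{thm:sufficient} and Corollary~\ref{cor:admissible}.

For Theorem~\ref{thm:obstruction}, suppose that $M(\Sigma,u)$ has a metric of nonnegative Ricci curvature. It is homeomorphic to $S^{10}\times T^k$ with $k>5$. By Theorem~\ref{thm:necessary} with $j=5$ and $p=3$, it has a connected cover of degree prime to $3$ which splits off a circle. This cover is $M(\Sigma,u\circ\pi)$ for a covering $\pi$ of tori of the same degree. Since $\pi$ induces an isomorphism on $H_1(\,\cdot\,;\Z_3)$, the form $\omega_{u\circ\pi}$ is again nondegenerate mod $3$. This contradicts Proposition~\ref{prop:nocircle}.

For Theorem~\ref{thm:main}, let $k:=n-10\geq6$. For odd $l\geq3$, put
\[
\omega_l:=dy_1\w(dy_2\w dy_3+dy_4\w dy_5+\cdots+dy_{l-1}\w dy_l).
\]
The $2$-form in parentheses is symplectic mod $3$ in the variables $y_2,\ldots,y_l$, so $\omega_l$ is nondegenerate mod $3$ on $\Z^l$. Let $\omega:=\omega_k$ if $k$ is odd, and $\omega:=\omega_{k-3}+dy_{k-2}\w dy_{k-1}\w dy_k$ if $k$ is even. Then $\omega$ is nondegenerate mod $3$ on $\Z^k$.

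Each monomial of $\omega$ is realized by a coordinate projection $T^k\to T^3$ followed by a map $T^3\to S^3$ of degree one. The generator of $H^3(S^3;\Z)$ is primitive, so the pointwise product $u$ of these maps has $\omega_u=\omega$. Let $M:=M(\Sigma,u)$. By Theorem~\ref{thm:obstruction}, $M$ has no metric of nonnegative Ricci curvature. The metrics $g_\delta$ of Theorem~\ref{thm:metrics} converge to a compact space, so for small $\delta$ their diameters are bounded by some $D$. Hence $D^{-2}g_\delta$ has $\sec\geq-CD^2\delta$, diameter at most one, and volume bounded below independently of $\delta$.
\end{proof}

\end{document}
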